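\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\row}{\mathrm{row}}

\title{The exact uncertainty exponent and explicit spectral gaps\\ for self-conformal measures on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\nu$ be a self-conformal measure for a holomorphic IFS on the plane, with arbitrary overlaps. We determine the exact exponent $\kappa$ in the fractal uncertainty principle between $\nu$ and its dual measures. The only obstructions are concentration near a point and concentration near a pair of lines. It follows that the transfer operators of the derivative cocycle have a spectral gap in the whole strip $|\Re s|<\kappa$, uniformly in the angular twist, and that $\nu$ has Fourier decay at an explicit rate. For a Kleinian Schottky group of dimension $\delta$ whose circular slices have dimension at most $\delta/2$, we obtain the Jakobson--Naud bound: the Selberg zeta function has finitely many zeros in $\Re s\ge\delta/2+\epsilon$.
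\end{abstract}

\section{Introduction}
\subsection{Spectral gaps and Fourier decay with explicit exponents}
For a Borel probability measure $\nu$ on $\C=\R^2$ write
$$\mathcal F_q(\nu)=\int \exp(2\pi i\langle q,x\rangle)\,d\nu(x).$$
Algom, Rodriguez Hertz and Wang \cite{ARW} proved that $\mathcal F_q(\nu)$ decays polynomially if $\nu$ is a non-linear self-conformal measure that does not live on an analytic curve. They derived this from a spectral gap for transfer operators in a thin strip around the imaginary axis. Their argument specifies neither the width of the strip nor the rate of decay, and they single out the evaluation of the rate as the harder problem. We bound both from below by a geometric invariant of $\nu$, which we show to be the exact exponent of an uncertainty principle.

Let $D$ be the closed unit disc and let $\Phi=\{f_a\}_{a\in\A}$ be a finite family of maps $D\to D$, holomorphic and injective near $D$, with $0<|f_a'|<1$ on $D$. For $w=w_1\dots w_n\in\A^*$ put $f_w=f_{w_1}\circ\dots\circ f_{w_n}$. Let $K$ be the attractor and $\pi:\A^{\mathbb N}\to K$ the coding map. Fix $z_0\in K$ and put $x_w=f_w(z_0)$. Let $\mathbb P$ be a shift invariant probability measure on $\A^{\mathbb N}$ whose cylinder masses $p_w=\mathbb P([w])$ satisfy
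\begin{equation}\label{qb}
p_{uv}\le Cp_up_v,
\end{equation}
and put $\nu=\pi\mathbb P$. If $\mathbb P$ is a Bernoulli measure with positive weights, $\nu$ is called \emph{self-conformal}. Condition \eqref{qb} also holds for Gibbs measures on subshifts of finite type.

We attach two families of measures to $\nu$. The \emph{magnifications} $\nu_u$, $u\in\A^*$, are the images of $\nu$ under $(f_u-x_u)/f_u'(z_0)$. The \emph{dual measures} $\nu^*_z$, $z\in K$, record the non-linearity: $\nu_z^*$ is the limit law, as $n\to\infty$, of $f_w''(z)/f_w'(z)$ when $w\in\A^n$ has probability $p_w$. Define
\begin{equation}\label{exps}
\alpha=\lim_{r\to0}\frac{\log\sup_{u,B}\nu_u(B)}{\log r},\qquad
\beta=\lim_{r\to0}\frac{\log\sup_{u,T}\nu_u(T)}{\log r},
\end{equation}
where $B$ runs over discs of radius $r$ and $T$ over straight strips of width $r$. Thus $\alpha$ is the Frostman exponent of $\nu$. Define $\alpha^*,\beta^*$ in the same way from the measures $\nu_z^*$, and put
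$$\kappa=\tfrac12\min\{\alpha,\ \alpha^*,\ \beta+\beta^*\}\in[0,1].$$
For a self-conformal measure, $s\in\C$ and $\ell\in\mathbb Z$, the transfer operator is
$$P_{s,\ell}\,g=\sum_{a\in\A}p_a\,|f_a'|^{-s}\big(f_a'/|f_a'|\big)^{\ell}\,g\circ f_a .$$

\begin{theorem}\label{main}
Let $\nu$ be a self-conformal measure.
\begin{enumerate}
\item For every $\epsilon>0$ there are $C,N_0>0$ and $\varrho<1$ such that, if $|\Re s|\le\kappa-\epsilon$ and $|\Im s|+|\ell|\ge N_0$,
$$\|P_{s,\ell}^n\|_{C^1(D)}\le C\,(|\Im s|+|\ell|)^4\varrho^{\,n}\qquad\text{for all }n\ge1.$$
\item $|\mathcal F_q(\nu)|=O(|q|^{-\alpha\kappa/15})$.
\item If $\Phi$ is not conjugate to a self-similar IFS and $K$ is not contained in an analytic curve, then $\kappa>0$.
\end{enumerate}
\end{theorem}

The size of this strip is easiest to appreciate for limit sets. Let $D_1,\dots,D_{2g}\subset\C$ be disjoint closed discs, $g\ge2$, paired by $i\mapsto\bar i$. Let $\gamma_i=\gamma_{\bar i}^{-1}$ be a M\"obius map taking the exterior of $D_{\bar i}$ onto the interior of $D_i$. These maps generate a classical Schottky group $\Gamma$, with limit set $\Lambda_\Gamma$ of dimension $\delta$. Let $\delta_\circ$ be the dimension of the largest circular slices. By this we mean the infimum of those $t$ for which, uniformly over all circles and lines, the part of $\Lambda_\Gamma$ within distance $r$ of the curve is covered by $O(r^{-t})$ discs of radius $r$. Put
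$$\mathcal L_{s,\ell}h=\sum_{i\ne\bar j}|\gamma_i'|^{s}\big(\gamma_i'/|\gamma_i'|\big)^{\ell}\,h\circ\gamma_i\qquad\text{on }D_j.$$

\begin{theorem}\label{schottky}
Let $\epsilon>0$. If $\max\{\delta/2,\delta_\circ\}+\epsilon\le\Re s\le\delta$ and $|\Im s|+|\ell|$ is large enough in terms of $\Gamma$ and $\epsilon$, then $\mathcal L_{s,\ell}h=h$ has no non-zero $C^1$ solution. In particular, the Selberg zeta function of $\Gamma\backslash\mathbb H^3$ has only finitely many zeros in
$$\Re s\ge\max\{\delta/2,\delta_\circ\}+\epsilon.$$
\end{theorem}

We make some comments on these statements.
\begin{enumerate}
\item Theorem \ref{main} assumes no separation and no doubling property. By Part (3) it applies under the non-linearity and irreducibility hypotheses of \cite{ARW}.

\item The term $\beta+\beta^*$ is a planar phenomenon and cannot be dropped. If all the $f_a$ are real and increasing on $[-1,1]$, then $\beta=\beta^*=0$, and $P^n_{0,\ell}1=1$ on $[-1,1]$ for every $\ell$.

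\item Jakobson and Naud \cite{JN} conjectured the threshold $\delta/2$ for convex co-compact surfaces. Theorem \ref{schottky} gives this upper bound in dimension three whenever $\delta_\circ\le\delta/2$, which holds on a non-empty open set of groups. For example, take $g\ge6$, centres $z_i$ with no four on a circle or line, a small common radius $r$, and $\gamma_i(z)=z_i+r^2/(z-z_{\bar i})$. A circle meets at most three of the doubled discs, and $\Gamma$ maps circles to circles. So at each generation a slice keeps at most $3$ out of $2g-1$ children, and $\delta_\circ/\delta\le\log3/\log(2g-1)+o(1)<1/2$ as $r\to0$. This survives small perturbations.

\item The exponent $\kappa$ is exact for the uncertainty principle, Theorem \ref{fup} below. We do not prove that there are resonances near the edge of the strip. For general weights a wider strip is expected, see \cite{FW}. We do not expect the Fourier exponent in Part (2) to be optimal.
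\end{enumerate}

We now describe related work. Spectral gaps that are uniform in the angular twist were obtained by Dolgopyat's method \cite{Dol} in Oh--Winter \cite{OW}, for hyperbolic Julia sets, and in \cite{ARW}. Polynomial Fourier decay in the plane and beyond was also proved by Li--Naud--Pan \cite{LNP}, Leclerc \cite{Le}, Baker--Khalil--Sahlsten \cite{BKS} and Banaji--Yu \cite{BY}, with small exponents that are not computed. On the line, Lequen--Sahlsten \cite{LS} have an explicit rate for Patterson--Sullivan measures of dimension above $1/2$.

The passage from uncertainty principles to spectral gaps is due to Dyatlov--Zahl \cite{DZa} and, for transfer operators, to Dyatlov--Zworski \cite{DZw}. For surfaces, Bourgain--Dyatlov \cite{BD} improved the threshold $\delta$ by an amount depending only on $\delta$, and Cohen--Dyatlov \cite{CD} recently found a small explicit gain for $\delta$ near $1/2$. In higher dimensions, uncertainty principles with small gains were proved by Backus--Leng--Tao \cite{BLT}, Cohen \cite{Co}, and in \cite{BKS}.

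\subsection{The uncertainty principle, and the method of proof}
Write $e(z)=\exp(i\Re z)$. For $\lambda\in\C$ and a measure $\mu$ on $\C$ let $F_\lambda g(y)=\int e(\lambda xy)g(x)\,d\mu(x)$. The following is our main technical result.

\begin{theorem}\label{fup}
For every $\Phi$ and $\mathbb P$ as above, as $N\to\infty$,
$$\sup_{|\lambda|=N,\ u\in\A^*,\ z\in K}\|F_\lambda\|_{L^2(\nu_u)\to L^2(\nu_z^*)}=N^{-\kappa+o(1)}.$$
Moreover, $\|F_\lambda\|_{L^2(\nu)\to L^2(\nu)}\le|\lambda|^{-\frac12\min\{\alpha,\alpha^*,2\beta\}+o(1)}$.
\end{theorem}

The kernel $e(\lambda xy)$ factors into layers, which consist of kernels of the same kind at lower frequencies. This makes the norm submultiplicative, as Dyatlov--Jin \cite{DJ} observed for discrete Cantor sets. We suppose that the best exponent is too small and study the near-extremal part of the operator. This general plan is inspired by Shmerkin's work on $L^q$ dimensions \cite{Sh}.

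We measure the near-extremal part by the smallest $L^2$ norm of the rows of a kernel that approximates it. If $\lambda$ moves along any segment, two adjacent layers fall out of alignment, and on average the rows shrink by a power (Lemma \ref{gain}). A single given frequency offers no such average. However, the frequency seen by the last layer is $\lambda$ times a derivative $f_w'$, where $w$ is distributed according to the rows of the other layers. In Section \ref{equi} we show that such derivatives spread out along segments, following the sum-product scheme of \cite{BD}. Hence the rows shrink by a fixed power at every frequency, and repeating this gives a contradiction.

The difficulty in the plane is that near-extremal functions may concentrate near lines. We deal with it by running the argument twice, the second time with one variable confined to a strip and the roles of the variables exchanged.

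\section{The uncertainty principle}
\subsection{Some notations and conventions}
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\Phi$, $\mathbb P$, on fixed exponents and numbers of factors, and on the constants implicit in the hypotheses. They never depend on scales, words, points or strips. Exponents never depend on implicit constants. We write $N^{o(1)}$ for a factor that is $\lesssim N^\epsilon$ for every $\epsilon>0$. Put $\alpha_0=\min\{\alpha,\alpha^*\}\le2$.

For a kernel $A(y,x)$ on a product of probability spaces, $\|A\|$ is its $L^2$ operator norm, $\|A\|_y=\|A(y,\cdot)\|_{L^2}$, and $\|A\|_{\row}=\sup_y\|A\|_y\ge\|A\|$. These norms do not increase if the measures are decreased. \emph{Products of kernels are pointwise}, and composition is written $\circ$. A \emph{multiplier} is a kernel
$$S(y,x)=\sum_k g_k(y)h_k(x),\qquad \sum_k\|g_k\|_\infty\|h_k\|_\infty\lesssim1.$$
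Then $\|SA\|\lesssim\|A\|$ and $\|SA\|_y\lesssim\|A\|_y$. Multipliers are closed under products and conjugation. By the exponential series, $e(\pm S)$ is a multiplier if $S$ is.

\subsection{Preliminaries}
Our assumptions on $\Phi$ persist on a slightly larger disc. Put $r_w=\sup_D|f_w'|$ and $\xi_z(w)=f_w''(z)/f_w'(z)$. The chain rule gives
\begin{equation}\label{xi}
\xi_z(uv)=\xi_z(v)+f_v'(z)\,\xi_{f_v(z)}(u).
\end{equation}
So $\xi_z(w)$ and its derivatives in $z$ are bounded uniformly in $w$, and $\xi_z$ extends to left-infinite words. We also have the standard distortion estimates
\begin{equation}\label{dist}
|f_w'(z)|\asymp r_w,\qquad r_{uv}\asymp r_ur_v,\qquad |f_w(z)-f_w(z')|\asymp r_w|z-z'|.
\end{equation}
We fix branches of $\log f_a'$ and define $\log f_w'$ by the chain rule.

The two families of measures have a common structure, which we call a \emph{cascade}. Write $\bar w$ for the reversal of $w$. For $u,w\in\A^*$ and $x\in\A^{\mathbb N}$, the \emph{direct cascade} is given by
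$$\phi_u(x)=\frac{f_u(\pi x)-x_u}{f_u'(z_0)},\qquad c_u(w)=\frac{x_{uw}-x_u}{f_u'(z_0)},\qquad\rho_u(w)=\frac{f_{uw}'(z_0)}{f_u'(z_0)}.$$
The \emph{dual cascade} is given, with $z=x_{\bar u}$, by
$$\phi_u(x)=\xi_z(\bar x),\qquad c_u(w)=\xi_z(\bar w),\qquad\rho_u(w)=f'_{\bar w}(z).$$
In the dual cascade, $p_w$ and $r_w$ stand for $p_{\bar w}$ and $r_{\bar w}$, and $\mathbb P$ for its time reversal. We call $u$ the \emph{state}. The measures $\phi_u\mathbb P$ are the $\nu_u$ in the first case, and the $\nu_z^*$ for a dense set of $z\in K$ in the second. By \eqref{xi} and \eqref{dist}, in both cases $\phi_u$ and $c_u$ are uniformly bounded, $|\rho_u(w)|\asymp r_w$, and
\begin{gather}
\phi_u(wx)=c_u(w)+\rho_u(w)\phi_{uw}(x),\qquad \rho_u(vw)=\rho_u(v)\rho_{uv}(w),\label{casc}\\
|c_{uv}(w)-c_v(w)|+|\rho_{uv}(w)/\rho_v(w)-1|\lesssim r_v.\label{forget}
\end{gather}

For $R\ge1$ let $\W(R)$ be the set of words with $p_w>0$ and $r_w<1/R$, no proper prefix of which satisfies the last inequality. Their cylinders partition $\A^{\mathbb N}$ up to a null set, and $r_w\asymp1/R$. Sets of words always carry the weights $p_w$. Any set of words with $r_w\asymp1/R$ is a union of $O(1)$ prefix-free sets, and also of $O(1)$ suffix-free sets.

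\begin{Lemma}\label{pos}
The limits defining $\alpha,\beta,\alpha^*,\beta^*$ exist, and Theorem \ref{main}(3) holds.
\end{Lemma}
\begin{proof}
Let $m(r)$ be one of the four suprema. Decomposing over $\W(1/r)$ and using \eqref{qb} and \eqref{casc}, we get $m(rr')\lesssim m(r)m(r')$. So the limits exist.

Assume the hypotheses of Part (3). The maps $(f_u-x_u)/f_u'(z_0)$ form a normal family with univalent limits. As $K$ lies in no analytic curve, there is $r_0>0$ such that no $\nu_u$ is supported in a strip of width $r_0$. So for some fixed $n$ and every $u$, each strip of width $r_0/3$ misses the $\phi_u$-image of some cylinder of length $n$. For a strip of width $r$, \eqref{casc} lets us apply this $\gtrsim\log(1/r)$ times in succession. Hence $\alpha\ge\beta>0$.

By \cite[Claim 2.2]{ARW} there is $c>0$ such that for all large $n$ some $v,v'\in\A^n$ satisfy $|\xi_z(v)-\xi_z(v')|\ge c$ on $D$. So the supports of the $\nu_z^*$ have diameter bounded below, and the same argument with discs gives $\alpha^*>0$.
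\end{proof}

The next definition refers to $\Phi$ itself, not to a cascade.

\begin{Definition}
A measure $m$ of mass $\lesssim1$ on words with $r_w\asymp1/H$ is \emph{$(H,\sigma)$-spread} if for every $z\in K$ and every disc $B$ of radius $1/H$,
$$m\{w:f_w(z)\in B\}+m\{w:\xi_z(w)\in B\}\lesssim H^{-\sigma}.$$
\end{Definition}

\begin{Lemma}\label{spread}
For every $\sigma<\alpha_0$, the weights $p_w$ on $\{r_w\asymp1/H\}$ are $(H,\sigma)$-spread. If $m$ is $(H,\sigma)$-spread and $m'$ is $(H',\sigma)$-spread, then the image of $m\times m'$ under concatenation is $(HH',\sigma)$-spread.
\end{Lemma}
\begin{proof}
The first assertion follows from the definition of $\alpha$ and $\alpha^*$. For the second, let $B$ have radius $1/(HH')$. If $f_{uv}(z)\in B$, then $x_u$ lies in a fixed disc of radius $O(1/H)$. Given $u$, by \eqref{dist} the point $f_v(z)$ lies in a disc of radius $O(1/H')$. Similarly, if $\xi_z(uv)\in B$, then by \eqref{xi} $\xi_z(v)$ lies in a fixed disc of radius $O(1/H')$. Given $v$, the point $\xi_{f_v(z)}(u)$ lies in a disc of radius $O(1/H)$.
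\end{proof}

\subsection{Factorization into layers}
Fix two cascades, each direct or dual. We mark the objects of the second by tildes. For $i,j\in\{0,1\}$ let $\K_{ij}(N)$ be the class of kernels
$$A(y,x)=1_T(\phi_u(x))\,1_{\tilde T}(\tilde\phi_{\tilde u}(y))\,e\big(\lambda\,\phi_u(x)\,\tilde\phi_{\tilde u}(y)\big),\qquad|\lambda|\asymp N.$$
Here $T=\C$ if $i=0$, and $T$ is a strip of width $\lesssim1/N$ if $i=1$. The index $j$ governs $\tilde T$ in the same way. Let $\kappa_{ij}\ge0$ be the supremum of those $t$ for which $\|A\|\lesssim N^{-t}$ on $\K_{ij}(N)$, for every choice of the constants implicit in the definition of the class.

A \emph{matrix of class} $\K_{ij}(N)$ is a matrix on $\tilde\W(N)\times\W(N)$ of the form
$$B(b,a)=1_T(c_u(a))\,1_{\tilde T}(\tilde c_{\tilde u}(b))\,e\big(\lambda\,c_u(a)\,\tilde c_{\tilde u}(b)\big).$$
We regard it as a kernel that is constant on products of cylinders. On $[a]$ we have $\phi_u=c_u(a)+O(1/N)$, and likewise on $[b]$. Hence every such matrix is a multiplier times a kernel of the class, and conversely, with the same $\lambda,u,\tilde u$ and with strips widened by $O(1/N)$.

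Let $N=R_1\cdots R_m$ with $R_l\ge1$. Parse
$$x=a_1a_2\dots a_m\,x',\qquad y=b_mb_{m-1}\dots b_1\,y',\qquad a_l\in\W(R_l),\ b_l\in\tilde\W(R_l).$$
Write $a_{<l}=a_1\dots a_{l-1}$ and $b_{>l}=b_m\dots b_{l+1}$. An \emph{$l$-th layer} is a function $C_l$ of $(a_{<l},a_l,b_{>l},b_l)$. Freezing $a_{<l}$ and $b_{>l}$ gives a matrix in $(b_l,a_l)$, called a \emph{block} of the layer. We write $[C_l]$ for the largest norm of a block. An \emph{$l$-th twist} is a unimodular function $U_l$ of $(a_{<l},b_{>l},b_l)$.

\begin{Lemma}\label{fact}
\begin{enumerate}
\item Every $A\in\K_{ij}(N)$ can be written as $A=S\prod_{l}U_lB_l$, where $S$ is a multiplier, the $U_l$ are twists, and $B_l$ is a layer whose blocks are matrices of class $\K_{ij}(R_l)$. These have states $ua_{<l}$, $\tilde ub_{>l}$ and frequency $\lambda\rho_u(a_{<l})\tilde\rho_{\tilde u}(b_{>l})$.
\item For arbitrary layers and twists,
$$\Big\|\prod_lU_lC_l\Big\|\lesssim\prod_l[C_l],\qquad\Big\|\prod_lU_lC_l\Big\|_y^2\lesssim\sum_{a_1,\dots,a_m}\prod_lp_{a_l}|C_l|^2 .$$
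\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{casc}, $\phi_u(x)=X_1+\dots+X_{m+1}$ and $\tilde\phi_{\tilde u}(y)=Y_m+\dots+Y_0$, where
$$X_l=\rho_u(a_{<l})\,c_{ua_{<l}}(a_l),\qquad Y_l=\tilde\rho_{\tilde u}(b_{>l})\,\tilde c_{\tilde ub_{>l}}(b_l)\qquad(1\le l\le m),$$
and $X_{m+1},Y_0$ are the remainders. We have $|X_l|\lesssim(R_1\cdots R_{l-1})^{-1}$ and $|Y_l|\lesssim(R_{l+1}\cdots R_m)^{-1}$. So for $k>l$ the factor $e(\lambda X_kY_l)$ is a multiplier. Put $U_l=e(\lambda Y_l\sum_{k<l}X_k)$ and $B_l=e(\lambda X_lY_l)$.

If $i=1$, the condition $\phi_u(x)\in T$ forces $c_{ua_{<l}}(a_l)$ into a strip of width $\lesssim1/R_l$ determined by $a_{<l}$. We insert the indicator of this strip in $B_l$ and put the original indicator in $S$. The same is done for $y$ if $j=1$. This proves (1).

For (2), by \eqref{qb} we may use the product weights $\prod p_{a_l}$ and $\prod\tilde p_{b_l}$. The second bound is then an identity. To apply the operator, sum over $a_m,a_{m-1},\dots,a_1$ in this order. The sum over $a_l$ takes a function of $(a_{<l},a_l,b_{>l})$ to a function of $(a_{<l},b_{>l},b_l)$. It is the direct sum of the blocks of $C_l$, followed by multiplication by $U_l$, so it has norm $[C_l]$.
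\end{proof}

\subsection{The key proposition, and the proof of Theorem \ref{fup}}
\begin{Proposition}\label{key}
For any two cascades and $j\in\{0,1\}$ we have $\kappa_{0j}\ge\min\{\alpha_0/2,\ \kappa_{1j}\}$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{fup}, assuming Proposition \ref{key}]
Apply the Proposition with $j=0$. Then apply it with $j=1$ and the two cascades exchanged. This gives
$$\kappa_{00}\ge\min\{\alpha_0/2,\kappa_{10}\}\ge\min\{\alpha_0/2,\kappa_{11}\}.$$
The norm of a kernel in $\K_{11}(N)$ is at most its Hilbert--Schmidt norm, which is the geometric mean of the masses of the two strips. So $2\kappa_{11}\ge\beta+\beta^*$ for one direct and one dual cascade, and $2\kappa_{11}\ge2\beta$ for two direct cascades. Both upper bounds follow, using continuity in $z$.

For the lower bound, suppose $|\Re(\lambda(x-x_0)(y-y_0))|\le1$ on $E\times E'$. After multiplication by unimodular functions of $x$ and of $y$, the kernel has real part at least $1/2$ there. So the norm is at least $\frac12(\nu_u(E)\nu_z^*(E'))^{1/2}$. For a small constant $c$, this applies when one set is a disc of radius $c/N$ and the other is the whole support. It also applies to the parts of the supports in two strips of width $c/N$ with directions $\omega,\omega'$, if $\arg\lambda$ is chosen so that $\lambda\omega\omega'\in i\R$. Now use \eqref{exps}.
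\end{proof}

\subsection{Proof of Proposition \ref{key}}
Write $\K=\K_{0j}$, $\theta=\kappa_{0j}$ and $\tau=\min\{\alpha_0/2,\kappa_{1j}\}-\theta$. Suppose towards a contradiction that $\tau>0$. In particular $\theta<1$.

\subsubsection{Localization and approximation}
\begin{Lemma}\label{loc}
Let $B$ be a matrix of class $\K(N)$ and $1\le W\le N$. Restrict $c_u(a)$ to a strip of width $1/W$, or restrict $\tilde c_{\tilde u}(b)$ to a disc of radius $1/W$. In either case the resulting matrix has norm at most $N^{-\theta+o(1)}W^{-\tau}$.
\end{Lemma}
\begin{proof}
Pass to the kernel and use Lemma \ref{fact} with two layers. In the first case take $R_1=W$. The blocks of the first layer may then be restricted to strips, so they are of class $\K_{1j}(W)$. In the second case take $R_2=W$. The rows of the second layer may be restricted to a disc of radius $O(1/W)$, so its blocks have Hilbert--Schmidt norm at most $W^{-\alpha_0/2+o(1)}$. In both cases the other layer contributes $(N/W)^{-\theta+o(1)}$.
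\end{proof}

Call $\eta\ge0$ \emph{admissible} if there is $\epsilon>0$ such that every $A\in\K(N)$ has an approximant $A^\circ$ with
\begin{equation}\label{adm}
\|A-A^\circ\|\lesssim N^{-\theta-\epsilon},\qquad\|A^\circ\|_{\row}\lesssim N^{-\eta}.
\end{equation}
Taking $A^\circ=A$ shows that $0$ is admissible. No $\eta>\theta$ is admissible, by the definition of $\theta$. We will reach a contradiction by finding $\eta_0>0$ such that
\begin{equation}\label{incr}
\eta\text{ admissible}\ \Longrightarrow\ \eta+\eta_0\text{ admissible}.
\end{equation}
Fix an admissible $\eta$. We are free to decrease $\epsilon$, and we assume $\theta+\epsilon\le1$.

We will use the following observation twice. Let $\Pi$ be the orthogonal projection onto the right singular vectors of a matrix $E$ with singular values at least $t$, and let $G$ be any matrix of the same size. If $g=\overline{G(y,\cdot)}$, then the conjugate of row $y$ of $G\circ\Pi$ is $\Pi g$, and
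\begin{equation}\label{proj}
\|E-G\circ\Pi\|\le t+\|E-G\|,\qquad\|\Pi g\|\le t^{-1}\|Eg\|.
\end{equation}

\begin{Lemma}\label{entries}
Every matrix $B$ of class $\K(N)$ has an approximating matrix $B^\circ$ that satisfies \eqref{adm} and has all entries $\lesssim N^{\theta+\epsilon-\eta}$.
\end{Lemma}
\begin{proof}
Write $B=SA$ and average $SA^\circ$ over products of cylinders. This gives a matrix $G$ satisfying \eqref{adm}. Put $B^\circ=G\circ\Pi$, with $E=B$ and $t=N^{-\theta-\epsilon}$. By \eqref{proj} it still satisfies \eqref{adm}. Each conjugated row $\Pi g$ equals $B^*h$ for some $h$ with $\|h\|\le t^{-1}\|\Pi g\|$. Since $|B|\le1$, we get $\|\Pi g\|_\infty\le\|h\|\lesssim N^{\theta+\epsilon-\eta}$.
\end{proof}

\subsubsection{Moving the frequency along a segment}
\begin{Definition}
For $F:\C\to[0,\infty)$ put $F^\sharp(\lambda)=\sup_{|\lambda'-\lambda|<1}F(\lambda')$. We call $F$ \emph{$(M,\tau)$-thin} if the mean of $F^\sharp$ over every segment of length $L\in[1,M^{1/2}]$ is $\lesssim L^{-\tau}$.
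\end{Definition}
Note that a thin function is $\lesssim1$.

\begin{Lemma}\label{gain}
Fix the states and $\tilde T$, and let $B_\lambda$, $|\lambda|\asymp M$, be the corresponding matrices of class $\K(M)$. There are matrices $B_\lambda^\circ$ with $\|B_\lambda-B_\lambda^\circ\|\lesssim M^{-\theta-\epsilon/3}$ such that, for every row $b$, the function
$$\lambda\mapsto M^{2\eta-3\epsilon}\|B_\lambda^\circ\|_b^2,$$
extended by zero, is $(M,\tau)$-thin.
\end{Lemma}
\begin{proof}
It suffices to prove this for the kernels $A_\lambda$. Indeed, we can then apply a multiplier and average over cylinders, and an average of thin functions is thin.

Put $R=M^{1/2}$. Write $\lambda=\lambda_0+t$, where $\lambda_0$ is a nearest point of a maximal $R$-separated subset of our annulus. A segment of length at most $R$, together with its unit neighbourhood, involves $O(1)$ points $\lambda_0$. So we fix $\lambda_0$, and factor $A_{\lambda_0}=SU_2B_1B_2$ by Lemma \ref{fact} with $R_1=R_2=R$. Since $|t|\le R$, the kernel
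$$t\phi_u\tilde\phi_{\tilde u}-tX_1Y_2=t(\phi_u-X_1)\tilde\phi_{\tilde u}+tX_1(\tilde\phi_{\tilde u}-Y_2)$$
is a multiplier. Hence $A_\lambda$ is a multiplier times $E_t$, where for all $t\in\C$ we define
$$E_t=e(tX_1Y_2)\,U_2B_1B_2,\qquad G_t=e(tX_1Y_2)\,U_2B_1^\circ B_2^\circ .$$
Here $B_l^\circ$ is obtained by applying Lemma \ref{entries} to each block. We regard $E_t,G_t$ as matrices with the product weights. As $X_1=c_u(a_1)$ and $Y_2=\tilde c_{\tilde u}(b_2)$, the factor $e(tX_1Y_2)$ is a twist. So Lemma \ref{fact} gives $\|E_t-G_t\|\le M^{-\theta-\epsilon/2+o(1)}$.

We approximate $E_t$ by $G_t\circ\Pi_t$, where $\Pi_t$ is defined from $E_t$ with threshold $M^{-\theta-\epsilon}$. By \eqref{proj} the error is $\lesssim M^{-\theta-\epsilon/3}$, and the squared norm of row $y=(b_2,b_1)$ is at most $M^{2\theta+2\epsilon}h(t)$, where
$$h(t)=\|E_tg_t\|^2,\qquad g_t=\overline{G_t(y,\cdot)},\qquad\|g_t\|\lesssim M^{-\eta}.$$
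We claim that for all $t_0\in\C$, $|\omega|=1$ and $1\le L\le R$,
\begin{equation}\label{mean}
\frac1L\int_0^Lh(t_0+r\omega)\,dr\le M^{-2\theta-2\eta+o(1)}L^{-\tau}.
\end{equation}
This implies the Lemma. Indeed, $h\ge0$ is a finite sum of exponentials with frequencies $O(1)$. So $h=h*\chi$ for a fixed Schwartz function $\chi$, whence $h^\sharp\le h*|\chi|^\sharp$ and \eqref{mean} holds for $h^\sharp$.

To prove \eqref{mean}, put $d(b_2')=Y_2(b_2')-Y_2(b_2)$. Then
$$(E_tg_t)(b_2',b_1')=\sum_{a_1}p_{a_1}\,e\big(t\,d(b_2')X_1(a_1)\big)\,B_1(b_2',b_1';a_1)\,V(a_1,b_2'),$$
where $V=U_2\sum_{a_2}p_{a_2}B_2\,g_0$ does not depend on $t$, and $\|V\|\le R^{-\theta+o(1)}M^{-\eta}$. Put $W=L^{1/2}$.

The rows with $|d(b_2')|<1/W$ have $Y_2(b_2')$ in a disc of radius $1/W$. By Lemma \ref{loc}, applied to the blocks of $B_2$, they contribute at most $M^{-2\theta-2\eta+o(1)}W^{-2\tau}$ to $h(t)$ for every $t$.

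For the other rows we use Gallagher's inequality, which follows from Plancherel's theorem: for vectors $v_a$ in a Hilbert space and real numbers $\varphi_a$,
$$\frac1L\int_0^L\Big\|\sum_a e^{ir\varphi_a}v_a\Big\|^2dr\lesssim L\int_\R\Big\|\sum_{\varphi\le\varphi_a\le\varphi+1/L}v_a\Big\|^2d\varphi .$$
We apply it for each fixed $b_2'$, in the space of functions of $b_1'$, with $\varphi_{a_1}=\Re(\omega\,d(b_2')X_1(a_1))$. The condition $\varphi\le\varphi_{a_1}\le\varphi+1/L$ confines $X_1$ to a strip $T_\varphi$ of width $1/(L|d(b_2')|)\le1/W$. By Lemma \ref{loc}, applied to the block of $B_1$, the right hand side is at most
$$R^{-2\theta+o(1)}W^{-2\tau}\,L\int_\R\|1_{T_\varphi}V(\cdot,b_2')\|^2d\varphi=R^{-2\theta+o(1)}W^{-2\tau}\|V(\cdot,b_2')\|^2.$$
Summing over $b_2'$ with its weights gives \eqref{mean}.
\end{proof}

\subsubsection{Proof of \eqref{incr}}
We use Theorem \ref{eq}, whose proof is independent of Proposition \ref{key}. Let $k,J,\gamma$ be the constants it gives for $\tau$ and $\sigma=(\alpha_0-2\theta)/2$. They do not depend on $\eta$. Put $J'=J+2k$, and decrease $\epsilon$ so that $\epsilon\le\min\{\sigma/4,\gamma/(12k)\}$. Let $n\ge2$ be an integer to be chosen. Given $A\in\K(N)$, define $R,H,M$ by
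$$H=R^n,\qquad M=H^k,\qquad N=H^{J'}M.$$
Factor $A=S\prod_{l=1}^mU_lB_l$ with $m=nJ'+1$, $R_1=\dots=R_{m-1}=R$ and $R_m=M$. Group the $a_l$, $l<m$, into \emph{syllables} of $n$ terms each, so that $a_{<m}=w_1\dots w_{J'}$.

\medskip\noindent\textbf{The layers $l<m$.} The \emph{type} of a prefix $w=w_1\dots w_i$, $i\ge1$, consists of $a_{ni-1}$, $a_{ni}$, and the square of side $R^{-2}$ in a fixed grid that contains $H^i\rho_u(w)$. The empty prefix has a type of its own. For each $i$ there are $\lesssim R^{C_1}$ types, where $C_1$ depends only on $\Phi$. Choose one representative prefix of each type.

Suppose $a_l$ belongs to the syllable $w_{i+1}$. By \eqref{casc} and \eqref{forget}, replacing $w_1\dots w_i$ by its representative changes the phase $\lambda X_lY_l$ by $O(R\cdot R^{-2})$. It therefore changes the block of $B_l$ by $O(R^{-1})$ in norm. Here we use that $\K$ imposes no strip on $x$. Let the block of $B_l^\circ$ be the approximant that Lemma \ref{entries} gives for the block with the representative prefix. Then $[B_l-B_l^\circ]\lesssim R^{-\theta-\epsilon}$, and $B_l^\circ$ depends on the earlier syllables only through their type.

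\medskip\noindent\textbf{The last layer.} Write $a_{<m}=wv$, where $w=w_1\dots w_J$. Then $r_v\asymp M^{-2}$. The block of $B_m$ has frequency $\lambda\rho_u(wv)$ and state $uwv$. By \eqref{forget}, replacing this state by $v$ changes the block by $O(M^{-1})$. Let the block of $B_m^\circ$ be the approximant from Lemma \ref{gain} for the state $v$ and this frequency. Then $[B_m-B_m^\circ]\lesssim M^{-\theta-\epsilon/3}$.

\medskip\noindent\textbf{The approximant.} Put $A^\circ=S\prod_lU_lB_l^\circ$. We have $[B_l],[B_l^\circ]\le R_l^{-\theta+o(1)}$. Replacing the layers one at a time, Lemma \ref{fact} gives
$$\|A-A^\circ\|\le N^{-\theta+o(1)}R^{-\epsilon/3}.$$
As $R$ is a fixed power of $N$, this is the first half of \eqref{adm}, with a new $\epsilon$.

Now fix $y$. For a type $\mathbf t$ of $w_1\dots w_{i-1}$, define a measure on the $i$-th syllable by
$$m_{i,\mathbf t}(w_i)=\prod_{n(i-1)<l\le ni}R^{2\eta}\,p_{a_l}|B_l^\circ|^2 .$$
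Summing over the $a_l$ from last to first shows that it has mass $\lesssim1$. By Lemma \ref{entries} it is $\lesssim H^{2\theta+2\epsilon}\prod p_{a_l}$. Since $\alpha_0-2\theta-2\epsilon>\sigma$, Lemma \ref{spread} shows that it is $(H,\sigma)$-spread. For the dual cascade this refers to the reversed words.

By Lemmas \ref{fact} and \ref{gain} there are $(M,\tau)$-thin functions $F_v$ such that
$$\|A^\circ\|_y^2\lesssim N^{-2\eta}M^{3\epsilon}\sum_{\mathbf t_1,\dots,\mathbf t_{J'}}\int F_v\big(\lambda\rho_u(wv)\big)\prod_{i=1}^{J'}dm_{i,\mathbf t_i}(w_i).$$
Here we dropped the requirement that $\mathbf t_i$ be the actual type of $w_1\dots w_{i-1}$, which only increases the sum.

Fix the types and $v$. In the direct cascade $\lambda\rho_u(wv)=\psi(f_w(z))f_w'(z)$, with $z=x_v$ and $\psi=\lambda f_v'(z_0)f_u'/f_u'(z_0)$. In the dual cascade it equals $\psi(f_{\bar w}(z))f_{\bar w}'(z)$, with $z=x_{\bar u}$ and $\psi=\lambda f'_{\bar v}$. In both cases $|\psi|\asymp MH^J$, and Theorem \ref{eq} bounds the integral over $w$ by $O(H^{-\gamma})$. Taking $n\ge4C_1J'/\gamma$, we obtain
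$$\|A^\circ\|_{\row}^2\lesssim N^{-2\eta}M^{3\epsilon}R^{C_1J'}H^{-\gamma}\le N^{-2\eta}H^{-\gamma/2}.$$
This is \eqref{incr} with $\eta_0=\gamma/(4(J'+k))$, which does not depend on $\eta$. Proposition \ref{key} follows.\hfill$\Box$

\section{Equidistribution of the derivative cocycle along segments}\label{equi}
The measures met in the last section are not known explicitly, and they change with the scale. We therefore need an estimate that is uniform over all spread measures. Such measures may live on a real subsystem, so we cannot expect $f_w'$ to spread out in more than one direction.

\begin{theorem}\label{eq}
For all $\sigma,\tau\in(0,1]$ there are integers $k,J$ and $\gamma>0$ with the following property. Let $M=H^k$, let $m_1,\dots,m_J$ be $(H,\sigma)$-spread, and let $F$ be $(M,\tau)$-thin. Let $z\in K$, and let $\psi$ be a function on $D$ with $|\psi|\asymp MH^J$ and with an $O(1)$-Lipschitz logarithm. Then, with $w=w_1\dots w_J$,
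$$\int F\big(\psi(f_w(z))f_w'(z)\big)\,dm_1(w_1)\cdots dm_J(w_J)\lesssim H^{-\gamma}.$$
\end{theorem}

The proof uses the real and the complex form of Bourgain's estimate \cite{Bo} for multiplicative convolutions.

\begin{theorem}[\cite{OSS}; {\cite[Proposition 3.1]{LNP}}]\label{sp}
Let $\mathbb F$ be $\R$ or $\C$, and let $\sigma>0$. There are $d\in\mathbb N$ and $\gamma\in(0,1)$ such that the following holds for $\lambda\in\mathbb F$ with $|\lambda|>1$. Let $\mu_1,\dots,\mu_d$ be measures of mass at most $1$, supported on $\{|t|\lesssim1\}$ if $\mathbb F=\R$ and on $\{|t|\asymp1\}$ if $\mathbb F=\C$. Suppose that for $|\lambda|^{-1}\le r\le|\lambda|^{-\gamma}$ they give mass $\lesssim r^\sigma$ to every interval of length $r$, respectively every strip of width $r$. Then
$$\Big|\int e(\lambda t_1\cdots t_d)\,d\mu_1(t_1)\cdots d\mu_d(t_d)\Big|\lesssim|\lambda|^{-\gamma}.$$
\end{theorem}
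The real case is the main theorem of \cite{OSS}, applied to the normalized measures. If one of the masses is below $|\lambda|^{-\gamma}$ there is nothing to prove.

We turn to the proof of Theorem \ref{eq}, and assume $H$ is large. If some $m_i$ has mass below $H^{-\sigma/2}$ we are done, since $F\lesssim1$. Otherwise we normalize the $m_i$ and halve $\sigma$. So the syllables $w_i$ are independent random words. By Lemma \ref{spread}, a string of $l$ consecutive syllables is $(H^l,\sigma)$-spread. In this section $|\cdot|$ of a string is its number of syllables.

\subsection{Non-concentration of derivatives}
\begin{Lemma}\label{frost}
Let $c$ be a string of $2n$ consecutive syllables, $u$ a fixed word, and $x\in K$. Then $\zeta=H^{2n}r_u^{-1}f'_{uc}(x)$ lies in any given disc of radius $r\in[H^{-n},H^{-3}]$ with probability $\lesssim r^{\sigma/12}$.
\end{Lemma}
\begin{proof}
Let $l\ge1$ be maximal with $r\le H^{-3l}$. Then $H^{-l}\le r^{1/6}$ and $2l\le n$. Split $c=ab$ into halves, and let $a'$ be an independent copy of $a$. Put $Q=f'_{ua}/f'_{ua'}$ and $y=f_b(x)$. By Cauchy--Schwarz, the square of our probability is at most $\Pr(|Q(y)-1|\lesssim H^{-3l})$.

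We have $|Q|\asymp1$, $|Q''|\lesssim1$ and $Q'(y)/Q(y)=\xi_y(ua)-\xi_y(ua')$. The last $l$ syllables of $a$ are spread, so $\Pr(|Q'(y)|<H^{-l})\lesssim H^{-\sigma l}$.

Now fix $a,a'$ and the first $l$ syllables of $b$. This confines $y$ to a disc of radius $O(H^{-l})$. By Taylor's formula, two points where $|Q'|\ge H^{-l}$ and $|Q-1|\lesssim H^{-3l}$ are either $\lesssim H^{-2l}$ or $\gtrsim H^{-l}$ apart. So the set of such points in our disc is covered by $O(1)$ discs of radius $H^{-2l}$. The next $l$ syllables of $b$ put $y$ in one of them with probability $\lesssim H^{-\sigma l}$. Thus our probability is $\lesssim H^{-\sigma l/2}\le r^{\sigma/12}$.
\end{proof}

\subsection{Choice of parameters and conditioning}
Let $d_1,\gamma_1$ be given by the real case of Theorem \ref{sp} for the exponent $\sigma/12$. Choose $\epsilon>0$ with
\begin{equation}\label{eps}
(d_1+1)\epsilon\le\min\{2^{-d_1-3}\gamma_1,\ \tau/8\}.
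\end{equation}
Let $d_2,\gamma_2$ be given by the complex case for the exponent $\epsilon/2$. Choose integers $i_0<i_1$ with $2^{i_0}\ge32/\gamma_1$ and $2^{i_1}\ge3\cdot2^{i_0}/\gamma_2$. Put $\delta_i=H^{-2^i}$ for $i_0\le i\le i_1$, and $\delta_\infty=\delta_{i_1}$. Finally, put
$$n=2^{i_1},\quad d=d_2+i_1d_1,\quad k=2(3d+2)n,\quad\gamma_0=\tfrac14\min\{\sigma,\epsilon\},\quad g=(i_1+1)\lceil5k/\gamma_0\rceil.$$

We choose $J$ so that $w=v_0W_1v_1\dots W_gv_g$, where $|v_l|=6k$ and each \emph{group} $W_l$ has the form
$$a\,u_0c_1u_1\dots c_du_d\,b,\qquad|a|=1,\quad|u_j|=n,\quad|c_j|=2n,\quad|b|=k+1.$$
We condition on all the $v_l$ and all the $u_j$. By the chain rule,
\begin{equation}\label{sum}
\Lambda:=\log\psi(f_w(z))+\log f_w'(z)=\text{const}+\sum_{l=1}^g\Lambda_l+O(M^{-6}),\qquad\Lambda_l=\log f'_{v_{l-1}W_l}(x_{v_l}),
\end{equation}
and the $\Lambda_l$ are independent. In each group put $\zeta_j=H^{3n}f'_{u_{j-1}c_j}(x_{u_j})$ for $1\le j\le d$. These variables are independent, have modulus $\asymp1$, and satisfy the bound of Lemma \ref{frost}.

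We decompose the law of each $\zeta_j$ greedily. As long as some strip of width $\delta_i$, $i_0\le i\le i_1$, carries remaining mass at least $\delta_i^\epsilon$, remove this mass and call it a \emph{piece of level $i$}. There are at most $\delta_i^{-\epsilon}$ such pieces. What is left at the end has \emph{level $\infty$}. It gives mass at most $r^{\epsilon/2}$ to every strip of width $r\in[\delta_{i_1},\delta_{i_0}]$.

There are $O(1)$ ways to assign a level to every $\zeta_j$ in every group. We fix one, and restrict the law of each $c_j$ accordingly, without normalizing. From now on $\mathbb E$ is the integral against the resulting product measure, which has mass at most $1$.

By the choice of $d$, each group contains either $d_2$ variables of level $\infty$, or $d_1$ variables of a common finite level. We \emph{select} such a family, and call its level the level of the group. At least $5k/\gamma_0$ groups have a common level $i$. Put
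$$\delta=\delta_i,\qquad L=\delta^{-1/4}\in[H^8,M^{1/4}],$$
and divide the circle of directions into $\lceil L\rceil$ equal arcs.

\subsection{Fourier decay away from a few directions}
\begin{Claim}\label{arcs}
Let $W_l$ have level $i$, and let $M^{1/2}\le S\le M$. There are $\lesssim L^{\tau/2}$ exceptional arcs such that $|\mathbb E\,e(s\Lambda_l)|\lesssim H^{-\gamma_0}$ whenever $S/2\le|s|\le2S$ and $\arg s$ lies outside them.
\end{Claim}
\begin{proof}
Split $b=b_1b_2$ so that $h=u_0c_1\dots c_du_db_1$ satisfies
$$\delta^{-1/2}\le SH^{-|h|}<H\delta^{-1/2}.$$
By the choice of $k$ this is possible, and $b_2$ is non-empty. Let $a',b_2'$ be independent copies of $a,b_2$, and put
$$\Delta=\log f'_{v_{l-1}a}-\log f'_{v_{l-1}a'},\qquad y=f_{b_2}(x_{v_l}),\qquad y'=f_{b_2'}(x_{v_l}).$$
For fixed $h$, apply Cauchy--Schwarz in $a$ and in $b_2$. Then apply Jensen's inequality in $h$. This gives
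$$|\mathbb E\,e(s\Lambda_l)|^4\le\mathbb E\,e\big(s[\Delta(f_h(y))-\Delta(f_h(y'))]\big).$$
For $t\in D$ we have $\Delta'(f_h(t))=\Delta'(x_{u_0})+O(H^{-n})$ and
$$f_h'(t)=(1+O(H^{-n}))\,H^{-3nd}\,\zeta_1\cdots\zeta_d\,f'_{u_db_1}(t).$$
Integrating from $y'$ to $y$, and using $H^{-n}\le\delta$, we get
$$s[\Delta(f_h(y))-\Delta(f_h(y'))]=sH^{-|h|}Z\,\zeta_1\cdots\zeta_d+O(H^{-1}),$$
where $Z=\Delta'(x_{u_0})H^{|u_db_1|}(f_{u_db_1}(y)-f_{u_db_1}(y'))$ is independent of the $\zeta_j$. By \eqref{dist}, $|Z|\asymp|\Delta'(x_{u_0})|\,|y-y'|\lesssim1$. Since $a$ and the first syllable of $b_2$ are spread, $|Z|\gtrsim H^{-2}$ outside an event of probability $O(H^{-\sigma})$.

Fix such a $Z$, and fix the unselected $\zeta_j$. It remains to estimate the integral of $e(\lambda\prod\zeta_j)$, with the product over the selected variables. Here $\lambda$ is a fixed multiple of $s$, and $\delta^{-3/8}\le|\lambda|\le\delta^{-5/8}$.

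If $i=\infty$, then $[|\lambda|^{-1},|\lambda|^{-\gamma_2}]\subset[\delta_{i_1},\delta_{i_0}]$. The complex case of Theorem \ref{sp} bounds the integral by $O(H^{-1})$, and there are no exceptional arcs.

Suppose $i$ is finite. Choose one piece for each selected variable; there are at most $\delta^{-d_1\epsilon}$ choices. On these pieces $\zeta_j=o_j+\omega_jt_j+O(\delta)$, with $o_j$ and $|\omega_j|=1$ fixed, $t_j$ real, and $|o_j|,|t_j|\lesssim1$. Up to an error $O(\delta^{3/8})$, the phase is a real polynomial that is affine in each $t_j$. Its top coefficient is $\lambda'=\Re(\lambda\prod\omega_j)$. Let $I$ be the integral over these pieces with this polynomial phase. One application of Cauchy--Schwarz for each variable gives
$$|I|^{2^{d_1}}\le\int e\Big(\lambda'\prod_j(t_j-t_j')\Big),$$
where $t_j'$ is an independent copy of $t_j$. By Lemma \ref{frost}, the law of $t_j-t_j'$ gives mass $\lesssim r^{\sigma/12}$ to intervals of length $r\in[\delta,H^{-3}]$. If $|\lambda'|\ge\delta^{-1/8}$, this range contains $[|\lambda'|^{-1},|\lambda'|^{-\gamma_1}]$. Then the real case of Theorem \ref{sp} and \eqref{eps} give $|I|\lesssim\delta^{(d_1+1)\epsilon}$.

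The opposite inequality $|\lambda'|<\delta^{-1/8}$ confines $\arg s$ to $O(1)$ of our arcs. Summing over the choices of pieces, our integral is therefore $O(\delta^\epsilon)$ unless $\arg s$ lies in one of $O(\delta^{-d_1\epsilon})$ \emph{bad} arcs. The bad arcs depend on $Z$ and on the unselected variables. Call an arc exceptional if it is bad with probability at least $\delta^\epsilon$. By Markov's inequality and \eqref{eps} there are $\lesssim\delta^{-(d_1+1)\epsilon}\le L^{\tau/2}$ exceptional arcs. Outside them,
$$|\mathbb E\,e(s\Lambda_l)|^4\lesssim H^{-1}+H^{-\sigma}+\delta^\epsilon\lesssim H^{-4\gamma_0}.\qedhere$$
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{eq}}
By \eqref{sum} and Claim \ref{arcs}, for each $S\in[M^{1/2},M]$ we have
\begin{equation}\label{small}
|\mathbb E\,e(s\Lambda)|\lesssim M^{-5}\qquad(S/2\le|s|\le2S)
\end{equation}
outside $O(L^{\tau/2})$ exceptional arcs.

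We may assume $F$ vanishes outside an annulus $|\lambda|\asymp M$. Put $G(x)=\sup_{|x'-x|<1/M}F(\exp x')$. Where $|\exp x|\asymp M$, the exponential maps a segment of length $L'/M\le M^{-1/2}$ to within $O(1)$ of a segment of length $\asymp L'$. So for $1\le L'\le M^{1/2}$, the mean of $G$ over any segment of length $\gtrsim L'/M$ is $\lesssim(L')^{-\tau}$.

Let $\chi\ge0$ be a Schwartz function with $\chi\ge1$ on the unit disc, whose Fourier transform is supported in $|s|\le1/2$. Put $\chi_M(x)=M^2\chi(Mx)$. Then $\mathbb E\,F(\exp\Lambda)\lesssim\mathbb E\,(G*\chi_M)(\Lambda)$. By a smooth partition of unity in frequency, write $\chi_M$ as the sum of one term with spectrum in $|s|\le2M^{1/2}$ and $O(L\log M)$ terms $\chi'$ with spectrum in a sector of angle $\asymp1/L$ in a dyadic annulus $|s|\asymp S$.

The first term has bounded $L^1$ norm and decays rapidly outside a disc of radius $M^{-1/2}$. It contributes $O(M^{-\tau/2})$.

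Each $\chi'$ is bounded by $S^2/L$ times a rapidly decaying function adapted to a centred rectangle with sides $1/S$ and $L/S$. Averaging along the long side gives $\|G*\chi'\|_\infty\lesssim L^{-\tau}$. So the sectors that meet exceptional arcs contribute $O(L^{-\tau/2}\log M)$ in total.

For any other sector, \eqref{small} shows that the function $x\mapsto\mathbb E\,\chi'(\Lambda-x)$ is $O(M^{-3})$. Moreover $\Lambda$ ranges in a disc of radius $O(\log M)$, and $L/S\le M^{-1/4}$. So this function has $L^1$ norm $O(M^{-2})$. As $G\lesssim1$, these sectors contribute $O(M^{-1})$ in total.

Since $L\ge H^8$, the sum of all contributions is $O(H^{-\tau})$. We sum over the assignments of levels and average over the conditioning. This proves the Theorem.\hfill$\Box$

\section{Proofs of Theorems \ref{main} and \ref{schottky}}
\subsection{From the uncertainty principle to the derivative cocycle}
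Given $s$ and $\ell$, put $\zeta=-\Im s-i\ell$ and $N=|\zeta|$, which we assume is large. Put
$$E_w=e(\zeta\log f_w')=|f_w'|^{-i\Im s}\big(f_w'/|f_w'|\big)^\ell .$$
Fix a large constant $C_0$ and let $\V=\{w:\ p_w>0,\ C_0^{-1}\le Nr_w\le C_0\}$.

\begin{Lemma}\label{matrix}
For any points $y_v\in f_v(D)$, the matrix $(E_w(y_v))_{v,w\in\V}$ has norm at most $N^{-\kappa+o(1)}$.
\end{Lemma}
\begin{proof}
Put $R=N^{1/2}$. Split each $v$ as $a_1a_2$ and each $w$ as $b_1b_2$, so that all four words have $r\asymp1/R$. Write $x=x_{a_1}$ and $y_v=x+t/R$. We have $\log f_w'=\log f'_{b_2}+\log f_{b_1}'\circ f_{b_2}$. Expanding the first term at $x$, and $\log f'_{b_1}$ at $x_{b_2}$, we get
\begin{align*}
\zeta\log f_w'(y_v)={}&\zeta\log f'_{b_2}(x)+\zeta\log f'_{b_1}(x_{b_2})\\
&+\zeta\,\xi_x(b_2)\,(y_v-x)+\zeta\,\xi_{x_{b_2}}(b_1)\,(f_{b_2}(x)-x_{b_2})+Q_w(x,t).
\end{align*}
The remainder $Q_w$ is holomorphic and uniformly bounded on a fixed polydisc that contains the range of $(x,t)$ in a compact subset. Its power series shows that it is a multiplier.

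The second term depends only on $w$, and the first is a twist depending on $(a_1,b_2)$. For fixed $a_1$, the third term is $\lambda(c_{a_1}(a_2)+O(1/R))\,\xi_x(b_2)$ with $|\lambda|\asymp R$, where $c$ refers to the direct cascade. For fixed $b_2$, the fourth term is $\lambda'c_{b_2}(a_1)\,\xi_{x_{b_2}}(b_1)$ with $|\lambda'|\asymp R$.

Split the index sets into $O(1)$ prefix-free families of $a$'s and suffix-free families of $b$'s. Up to multipliers, the exponentials of the third and fourth terms are then restrictions of the kernels in Theorem \ref{fup}. So they have norm at most $R^{-\kappa+o(1)}$. Sum over $a_2$ and then over $a_1$, as in Lemma \ref{fact}(2).
\end{proof}

\begin{Lemma}\label{block}
Let $g_w\in C^1(D)$ and $h=\sum_{w\in\V}p_wE_wg_w$. Then
$$\sum_{v\in\V}p_v\|h\circ f_v\|_{C^1}^2\le N^{-2\kappa+o(1)}\sum_{w\in\V}p_w\|g_w\|_{C^1}^2.$$
\end{Lemma}
\begin{proof}
Normalize the last sum to be $1$, and let $y_v\in f_v(D)$ be arbitrary. Write
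$$g_w=\sum_{0\le j\le\log_2N}g_{w,j}+O(\|g_w\|_{C^1}/N),$$
where $g_{w,j}$ is constant on dyadic squares of side $2^{-j}$ and $|g_{w,j}|\lesssim2^{-j}\|g_w\|_{C^1}$. For each $j$ apply Lemma \ref{matrix} on each of the $O(4^j)$ squares, and add the squared norms. As $\kappa\le1$, we get $\sum_vp_v|h(y_v)|^2\le N^{-2\kappa+o(1)}$.

Next, $\partial_zE_w=\frac i2\zeta\xi_z(w)E_w$, and similarly for $\partial_{\bar z}$. So, up to an error $O(1/N)$, the components of $N^{-1}\nabla h$ are sums of the same form as $h$, and they obey the same bound. Since $|f_v'|\asymp1/N$ and the $y_v$ are arbitrary, the Lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (3) was proved in Lemma \ref{pos}. Put $\|g\|_{(N)}^2=\sum_{v\in\W(N)}p_v\|g\circ f_v\|_{C^1}^2$, so that $\|g\|_{(N)}\lesssim\|g\|_{C^1}$.

\medskip\noindent\textbf{Part (1).} Let $T_jg=\sum p_w|f_w'|^{-\Re s}E_w\,g\circ f_w$, with the sum over the words in $\W(N)$ of length $j$. Define $T_j'$ in the same way with the words of length $j$ that have $r_w\ge1/N$. Both vanish unless $j\le C_2\log N$, for some $C_2=C_2(\Phi)$. By Lemma \ref{block},
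$$\|T_jg\|_{(N)}\le N^{\Re s-\kappa+o(1)}\|g\|_{(N)}\le N^{-\epsilon/2}\|g\|_{(N)}$$
for large $N$. Since $|\Re s|\le1$, direct differentiation gives $\|T'_{j'}T_jg\|_{C^1}\lesssim N^3\|g\|_{(N)}$.

Parsing the words of length $n$ from the left, we have
$$P^n_{s,\ell}=T_n'+\sum_{m\ge1}\ \sum_{j_1+\dots+j_m+j'=n}T'_{j'}T_{j_m}\cdots T_{j_1}.$$
Only $m\ge n/(C_2\log N)-1$ contribute, and each such $m$ has $O((C_2\log N)^m)$ terms. So for large $N$ the double sum has $C^1$ norm
$$\lesssim N^3\log N\sum_{m\ge n/(C_2\log N)-1}N^{-\epsilon(m-1)/3}\lesssim N^4\exp\Big(-\frac{\epsilon n}{3C_2}\Big).$$
The term $T_n'$ has norm $O(N^2)$ and vanishes for $n>C_2\log N$, so it obeys the same bound.

\medskip\noindent\textbf{Part (2).} We may assume $\kappa>0$. Let $m$ be the least integer with $(m-1)\kappa>2$, and define $M$ by $|q|=M^{m+3}$. Let $w$ be the concatenation of $m$ independent words from $\W(M)$. We first show that for $z\in K$,
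\begin{equation}\label{dens}
\Pr\big(\log f_w'(z)\in B\ \bmod 2\pi i\big)\lesssim M^{-2}\qquad\text{for all discs }B\text{ of radius }1/M.
\end{equation}

The Fourier transform of this law at the frequency $\zeta$ is $Q^m1(z)$, where $Qg=\sum_{v\in\W(M)}p_vE_v\,g\circ f_v$. Let $N=|\zeta|\le M$, and split each $v\in\W(M)$ as $v_1v_2$ with $v_2\in\V$. Then $E_v=E_{v_2}\cdot(E_{v_1}\circ f_{v_2})$, and the second factor is bounded in $C^1$. For given $v_2$, the words $v_1$ that occur have total weight $O(1)$. Also, $\W(M)$ refines $\W(N)$. So Cauchy--Schwarz and Lemma \ref{block} give $\|Qg\|_{(N)}\le N^{-\kappa+o(1)}\|g\|_{(N)}$.

As $\|Qg\|_\infty\le\|g\|_{(N)}$, we obtain $|Q^m1(z)|\le N^{-(m-1)\kappa+o(1)}$. The Fourier transform therefore has bounded integral over the frequencies $|\zeta|\le M$ in $\R\times\mathbb Z$. This proves \eqref{dens}.

Now let $v\in\W(M^2)$ be a further independent word, so that $\nu=\mathbb E\,f_wf_v\nu$. Replacing $f_w$ on $f_v(D)$ by its linearization at $x_v$ changes the phase by $O(|q|M^{-m-4})=O(M^{-1})$. Hence
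$$|\mathcal F_q(\nu)|\le\mathbb E\,|\mathcal F_{q'}(\nu_v)|+O(M^{-1}),\qquad q'=q\,\overline{f_w'(x_v)f_v'(z_0)}.$$
Here $|q'|\asymp M$. By \eqref{dens}, given $v$, the point $q'$ lies in any unit square with probability $O(M^{-2})$.

The measure $\nu_v$ has bounded support and gives mass at most $M^{-\alpha+o(1)}$ to discs of radius $1/M$. So by Plancherel's theorem, the suprema of $|\mathcal F_{q'}(\nu_v)|^2$ over the unit squares in $|q'|\lesssim M$ add up to at most $M^{2-\alpha+o(1)}$. Therefore $|\mathcal F_q(\nu)|\le M^{-\alpha/2+o(1)}$. Finally, $m\le2/\kappa+2$ and $\kappa\le1$, so
$$\frac{\alpha}{2(m+3)}\ge\frac{\alpha\kappa}{4+10\kappa}>\frac{\alpha\kappa}{15}.$$
This proves Part (2).\hfill$\Box$

\subsection{Proof of Theorem \ref{schottky}}
Let $\iota_j:D\to D_j$ be affine bijections. Fix a large $n$. Take as alphabet the reduced words $i_0\dots i_n$, with the maps
$$\iota_{i_0}^{-1}\gamma_{i_0}\cdots\gamma_{i_{n-1}}\iota_{i_n}:D\to D.$$
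For $n$ large these are contractions. Allow one letter to follow another if the first index of the later one equals the last index of the earlier one. Let $\mathbb P$ be the Gibbs measure on this subshift with $p_w\asymp r_w^\delta$ for allowed words.

We estimate the four exponents using standard facts on Schottky groups, see \cite{LNP}. The Patterson--Sullivan measure $\mu$ is Ahlfors $\delta$-regular. So it gives mass at most $r^{\delta-\delta_\circ-o(1)}$ to the $r$-neighbourhood of any circle or line. Each $\nu_u$ is comparable to a sum of uniformly bi-Lipschitz M\"obius images of the measures $\mu|_{D_j}$. Hence $\alpha\ge\delta$ and $\beta\ge\delta-\delta_\circ$.

If an allowed word $w$ has $f_w=\iota_i^{-1}\gamma\iota_j$ with $\gamma\in\Gamma$, then
$$\xi_z(w)=\frac{-2\iota_j'}{\iota_j(z)-\gamma^{-1}(\infty)}.$$
The point $\gamma^{-1}(\infty)$ lies in the Schottky disc of the inverse word. This disc has diameter $\asymp r_w$, so its $\mu$-mass is $\asymp p_w$, and it is at distance $\gtrsim1$ from $D_j$. So $\nu_z^*$ is also dominated by a constant times a sum of $O(1)$ uniformly bi-Lipschitz M\"obius images of pieces of $\mu$. Hence $\alpha^*\ge\delta$ and $\beta^*\ge\delta-\delta_\circ$. We conclude that
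$$\delta-\kappa\le\max\{\delta/2,\delta_\circ\}.$$

Suppose $\mathcal L_{s,\ell}h=h$, and put $h_j=h\circ\iota_j$. Define $E_w$ and $N$ using $-s$ in place of $s$. Iterate the equation along each branch until $r_w<1/N$ for the first time. This gives
$$h_j=\sum_wk_w\,|f_w'|^{\Re s}E_w\,h_{i(w)}\circ f_w,$$
where $w$ runs over a subset of $\V$, the $k_w$ are constants of modulus $\asymp1$, and $i(w)$ is the first index of $w$. Since $p_w\asymp N^{-\delta}$, Lemma \ref{block} shows that $I=\sum_j\sum_{v\in\V}p_v\|h_j\circ f_v\|_{C^1}^2$ satisfies
$$I\le N^{2(\delta-\Re s-\kappa)+o(1)}I\le N^{-2\epsilon+o(1)}I.$$
For large $N$ this forces $I=0$, and then $h=0$ by the formula for $h_j$.

By Guillop\'e--Lin--Zworski \cite{GLZ}, the Selberg zeta function is entire and equals the Fredholm determinant of $1-\mathcal L_{s,0}$ on a space of real-analytic functions. So each of its zeros gives a non-zero solution of $\mathcal L_{s,0}h=h$. It has no zeros in $\Re s>\delta$, where its Euler product converges, and finitely many in any compact set. The Theorem follows.\hfill$\Box$

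\end{document}
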